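\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cas}{Cas}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\mf}{\mathfrak}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{ques}{Question}

\begin{document}

\title[Families of left-invariant Einstein metrics]{Continuous families of left-invariant Einstein metrics on compact simple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all but finitely many compact connected simple Lie groups carry uncountably many left-invariant Riemannian Einstein metrics up to isometry and homothety. More precisely, for every $k$ and all sufficiently large $N$, the groups $SO(N)$, $SU(N)$ and $Sp(N)$ carry $k$-parameter families of pairwise non-homothetic left-invariant Einstein metrics.

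\vspace{2mm}\noindent Key words and phrases: Einstein metric, compact simple Lie group, finiteness problem, Ledger--Obata space, electrical network.
\end{abstract}

\maketitle

\section{Introduction}

A Riemannian metric $g$ is called Einstein if $\Ric(g)=\lambda g$ for a constant $\lambda$. For invariant metrics on a compact homogeneous space $G/H$ this is a system of algebraic equations. C.~B\"ohm, M.~Wang and W.~Ziller \cite{BWZ} proved that its solutions of volume one form finitely many compact components. The finiteness problem asks whether there are only finitely many solutions up to isometry and homothety, see Open Problem~1.1 in \cite{Jab}. This paper deals with the case of left-invariant metrics on a compact simple Lie group.
\smallskip

Many such Einstein metrics are known. Naturally reductive ones were found by G.R.~Jensen \cite{Jen} and by J.E.~D'Atri and W.~Ziller \cite{DZ}. For others see, for instance, \cite{AMS,YD}. Each of these constructions gives finitely many metrics on a given group. Finiteness is classical for $SU(2)$, and it follows for $SU(2)\times SU(2)$ from the classification recently completed by S.~Gu and W.~Qi \cite{GQ}. For spaces with pairwise inequivalent isotropy summands see \cite{BF}. We know of no earlier example of a compact Lie group with infinitely many non-homothetic left-invariant Riemannian Einstein metrics.

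\begin{theorem}\label{thm1}
For every $k\geq 1$ there is $N_0$ with the following property. Let $G$ be a connected Lie group with Lie algebra $\mf{so}(N)$, $\mf{su}(N)$ or $\mf{sp}(N)$, where $N\geq N_0$. Then $G$ carries a real-analytic family of pairwise non-isometric left-invariant Riemannian Einstein metrics, parameterized by an open ball in $\R^k$. All these metrics have the same Einstein constant and the same volume.
\end{theorem}

Thus finiteness fails for all but finitely many compact connected simple Lie groups, and the dimension of the moduli space tends to infinity with the rank.
\smallskip

The proof requires an existence theorem for the Ledger--Obata spaces $F^X/\diag(F)$, where $F$ is a compact simple Lie group and $X$ is a finite set. Let $Q$ denote minus the Killing form. An invariant metric on such a space is a quadratic form $\sum_{i<j}c_{ij}\,Q(\xi_i-\xi_j,\xi_i-\xi_j)$ on $\mf f^X$, and the Einstein equation for the numbers $c_{ij}$ does not depend on $F$, see \cite{CNN}. We denote a graph and its vertex set by the same letter.

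\begin{theorem}\label{thm2}
Let $Y$ be a finite simple $2$-connected graph, and let $\Gamma$ be a group of automorphisms of $Y$ such that adjacent vertices lie in different orbits. For every $\delta>0$ there are a $\Gamma$-invariant subdivision $X$ of $Y$ and a $\Gamma$-invariant homogeneous Einstein metric on $F^X/\diag(F)$ such that
\begin{equation}\label{shape}
1-\delta<c_{ij}<1\ \text{ if $i,j$ are adjacent in $X$},\qquad 0<c_{ij}<\delta\ \text{ otherwise}.
\end{equation}
\end{theorem}

We apply Theorem \ref{thm2} to a graph with an involution, and we twist the solution by an involution of $F$. This gives an Einstein metric on a power of $F$, which we embed into $G$ as a small fibre, in the manner of \cite{Jen,DZ}. The symmetries of the graph allow us to insert a rotation by an arbitrary angle along certain cycles without disturbing the Einstein equation. The linear version of this effect is known in physics as Aharonov--Bohm caging \cite{VMD}.
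\smallskip

Section 2 contains formulas for the scalar curvature in terms of electrical networks. Theorem \ref{thm2} is proved in Section 3. In Section 4 we construct one Einstein metric on each large classical group. In Section 5 we deform this metric, prove Theorem \ref{thm1}, and state two questions.

\section{Networks and the scalar curvature function}

\subsection{The variational principle}
Let $\mf g$ be a compact semisimple Lie algebra with structure constants $C_{abc}$ in a $Q$-orthonormal basis. We identify inner products with positive definite endomorphisms by means of $Q$, and put
$$
T(A,A',A'')=\sum C_{abc}C_{a'b'c'}A_{aa'}A'_{bb'}A''_{cc'}.
$$
The usual formula for the scalar curvature \cite[Ch.~7]{Bes} gives
\begin{equation}\label{F}
\F_{\mf g}(g):=4\,\mathrm{scal}(g)+\log\det g=2\tr g^{-1}-T(g,g^{-1},g^{-1})+\log\det g .
\end{equation}
The gradient of $\F_{\mf g}$ is $g-4\Ric(g)$. Hence, for any group $H$ of automorphisms, the critical points of $\F_{\mf g}$ on the set of $H$-invariant metrics are exactly the $H$-invariant metrics with $\Ric=\frac14 g$.

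\subsection{Parameterization by networks}
Let $|X|=n+1$. A {\it network} on $X$ is a family of real numbers $c_{ij}=c_{ji}$, $i\neq j$, such that $\E(f)=\sum_{i<j}c_{ij}(f_i-f_j)^2$ is positive definite on functions modulo constants. Norms of functions, forms and operators in this section are Hilbert--Schmidt norms with respect to $\E$. Put $c_i=\sum_jc_{ij}$ and $(Lf)_i=\sum_jc_{ij}(f_i-f_j)$.

Choose a base vertex $v$. Let $A$ be the matrix of $\E$ on the functions vanishing at $v$, and let $P=A^{-1}$, extended by $P_{vi}=0$. The choice of $v$ identifies $F^X/\diag(F)$ with the group $F^n$, and the metric with $A\otimes Q$ (see \cite{CNN}). Then \eqref{F} equals $\dim F\cdot\Phi$, where
$$
\Phi=S+\log\det A,\qquad S=2\tr P-\sum_{i,j}A_{ij}P_{ij}^2 .
$$
This expression for $S$ is the scalar curvature formula of \cite{CNN}, written for the Gram matrix. Neither $S$ nor $\det A$ depends on $v$.

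For a pair $e=ij$ define the potential $u_e$ by $\E(u_e,f)=f_j-f_i$. Its energy $d_e=d_{ij}=\E(u_e)$ is the effective resistance. Recall that
\begin{equation}\label{basic}
d_e=\max_f\frac{(f_j-f_i)^2}{\E(f)}\geq\frac1{c_i},\qquad \sum_e c_e\,u_e\otimes u_e=\mathrm{Id}.
\end{equation}
If $c\geq0$, then $c_ed_e\le1$, with strict inequality when $e$ lies on a cycle of positive conductances. In this case also $P_{ij}\geq0$, with strict inequality when $i$ and $j$ are joined by a path of positive conductances avoiding $v$.

\subsection{The first variation}
Let $\circ$ be the entrywise product of matrices, $\mathbf 1$ the vector of ones on $X\setminus\{v\}$, and $M_f$ the operator of multiplication by $f$. The quadratic form
$$
b(f):=2f^T(A\circ P-I)f=\|M_f-M_f^*\|^2
$$
is nonnegative, and $b(f+\mathbf 1)=b(f)$. This is M.~Fiedler's inequality \cite{Fie}. If $\dot A=-\xi\xi^T$, then $\dot P=(P\xi)(P\xi)^T$, and therefore
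\begin{equation}\label{var}
\dot\Phi=\xi^T(P\circ P)\xi-\xi^TP\xi-b(P\xi).
\end{equation}
For a pair $e=vj$, take $v$ as the base vertex and put $b_e=b(u_e)$. Then
\begin{equation}\label{grad}
\partial\Phi/\partial c_e=d_e-d_e^2+b_e .
\end{equation}
We write $c/e$ for the network obtained by identifying $v$ with $j$.

\begin{lem}\label{first}
For every network and every pair $e=vj$,
$$
{\rm(i)}\ \ 2S\geq\sum_{i<l}c_{il}d_{il}^2;\qquad
{\rm(ii)}\ \ \Phi(c)\le\Phi(c/e)+d_e-\log d_e;\qquad
{\rm(iii)}\ \ (1-c_ed_e)^2\le b_ec_vc_j .
$$
\end{lem}

\begin{proof}
Put $p_i=P_{ii}=d_{vi}$. Substituting $d_{il}=p_i+p_l-2P_{il}$ into $\sum L_{il}d_{il}^2$, we obtain
\begin{equation}\label{Sform}
2S=\sum_{i<l}c_{il}d_{il}^2+\E(p),
\end{equation}
which gives (i). Next, $\partial(S-d_e)/\partial c_e=b_e\geq0$. By \eqref{Sform}, $S-d_e$ tends to $S(c/e)$ as $c_e\to\infty$. The determinant for $c/e$ is $d_e\det A$, so (ii) follows. Finally, $b_e=\|B_e\|^2$, where
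$$
B_e(\varphi,\psi)=\E(u_e\varphi,\psi)-\E(\varphi,u_e\psi)
$$
for $\varphi,\psi$ vanishing at $v$. If $\varphi$ is the indicator of $j$, then $B_e(\varphi,\mathbf 1)=c_ed_e-1$, $\E(\varphi)=c_j$ and $\E(\mathbf 1)=c_v$. This gives (iii).
\end{proof}

\subsection{The second variation}

\begin{lem}\label{convex}
There is an absolute constant $\delta_0\in(0,\frac1{10})$ with the following property. Let $\delta\le\delta_0$, let $c\geq0$, and let $\mathcal I$ be a set of pairs with $c_e\geq1-\delta$, $d_e\geq1-\delta$ and $b_e\le3\delta$. Then the Hessian of $\Phi$ in the variables $c_e$, $e\in\mathcal I$, is at least $\frac34I$.
\end{lem}

\begin{proof}
For $e=vj$ and arbitrary functions modulo constants we have
$$
B_e(\varphi,\psi)=\sum_{i,l}c_{il}\bigl(u_e(l)-u_e(i)\bigr)\varphi_i\psi_l-(\varphi_v\psi_j-\varphi_j\psi_v).
$$
Indeed, the right-hand side is correct when $\varphi_v=\psi_v=0$, and it vanishes when one argument is constant. Put $r_{ef}=\E(u_e,u_f)$. Since $\partial u_e/\partial c_f=-r_{ef}u_f$, we get $\partial B_e/\partial c_f=-r_{ef}B_f$. The inverse of $\E$ has derivative $-u_f\otimes u_f$. Hence \eqref{grad} gives
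$$
\frac{\partial^2\Phi}{\partial c_e\partial c_f}=\Bigl[(2d_e-1)r_{ef}^2-2\|B_e(u_f,\cdot)\|^2\Bigr]-2r_{ef}\langle B_e,B_f\rangle .
$$
Let all indices lie in $\mathcal I$. By \eqref{basic}, $d_e=1+O(\delta)$, the matrix $(r_{ef})$ has operator norm at most $(1-\delta)^{-1}$, and
$$
\sum_{f\neq e}r_{ef}^2\le\frac{d_e(1-c_ed_e)}{1-\delta}=O(\delta),\qquad \sum_f\|B_e(u_f,\cdot)\|^2\le\frac{b_e}{1-\delta}=O(\delta).
$$
The matrix in brackets is symmetric, because the other two matrices are. By these row estimates it equals $I+O(\delta)$ in operator norm. By Schur's product theorem, $(r_{ef}\langle B_e,B_f\rangle)$ has operator norm at most $(1-\delta)^{-1}\max b_e=O(\delta)$.
\end{proof}

\subsection{Zero conductances}
Let $\dot c$ be the gradient of $\Phi$ for the metric $\tr(P\dot AP\dot A)$ on the set of networks. This metric does not depend on the base vertex.

\begin{lem}\label{cone}
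Let $c\geq0$ and $c_{ij}=0$. Then $\dot c_{ij}\geq0$. The inequality is strict if the graph of positive conductances is $2$-connected and $i,j$ have a common neighbour in it.
\end{lem}

\begin{proof}
Choose the base vertex outside $\{i,j\}$. The gradient is $\dot A=A-A(P\circ P)A+2A\circ P-2I$, so $\dot c_{ij}=(L(P\circ P)L)_{ij}$. Apply the identity $(Lf^2)_i=2f_i(Lf)_i-\sum_sc_{is}(f_s-f_i)^2$ in each of the two indices of $P$. The terms containing $c_{ij}$ vanish, and we get
$$
\dot c_{ij}=\sum_{s,t}c_{is}c_{jt}\,\E(u_{is},u_{jt})^2 .
$$
If $s$ is a common neighbour, then $\E(u_{is},u_{js})$ is the entry $P_{ij}$ for the base vertex $s$. It is positive by $2$-connectedness.
\end{proof}

\section{The proof of Theorem \ref{thm2}}

We prove a stronger statement, which allows small perturbations of $\Phi$.

\begin{prop}\label{robust}
For $Y,\Gamma,\delta$ as in Theorem \ref{thm2}, there are a $\Gamma$-invariant subdivision $X$ and a relatively compact open subset $U$ of the set of $\Gamma$-invariant networks satisfying \eqref{shape}, such that every function sufficiently $C^2$-close to $\Phi$ on $\overline U$ has a critical point in $U$.
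\end{prop}

We will minimize $\Phi$ in the conductances of the edges. Then we will maximize in the other conductances and also in the lengths of the subdivided edges. Comparison with contracted graphs will show that no constraint is active.

Let $\Delta$ be the maximal degree in $Y$. We may assume that $\delta\le\delta_0$ and $\delta<1/(\Delta+1)$.

\subsection{Minimization on the edges}
Let $X$ be a connected graph, possibly with multiple edges. A system of {\it links} on $X$ is a family $a=(a_{ij})$ of nonnegative conductances on all pairs of vertices, adjacent or not. Put $m_i=\sum_ja_{ij}$. Let $x=(x_e)$ run over the cube of conductances $1-\delta\le x_e\le1$ on the edges of $X$, and define
$$
W(X,a)=\min_x\Phi(x+a)-n .
$$
For a single vertex $W=0$. A point of the cube is {\it stationary} for a function if all inward directional derivatives at this point are nonnegative.

\begin{lem}\label{inner}
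Suppose that $X$ is simple and that every edge has an end $i$ with $\deg i+m_i<1/\delta$. Then $x\mapsto\Phi(x+a)$ has exactly one stationary point $x(a)$, and
$$
\Phi(x+a)\geq\Phi(x(a)+a)+\tfrac14|x-x(a)|^2\quad\text{on the cube.}
$$
\end{lem}

\begin{proof}
Let $y$ be a stationary point, and put $\Psi(x)=\Phi(x+a)-\frac14|x-y|^2$. Consider any stationary point of $\Psi$, and let $\mathcal I$ be the set of edges with $\partial\Psi/\partial x_e=0$ there. For $e\in\mathcal I$ we have $d_e-d_e^2+b_e\le\delta/2$ and $\delta<d_e\le(1-\delta)^{-1}$. It follows that $d_e\geq1-\delta$ and $b_e\le3\delta$. By Lemma \ref{convex}, the Hessian of $\Psi$ in these variables is positive definite. In each remaining variable the point lies on the boundary, and the inward derivative is positive. So every stationary point of $\Psi$ is a strict local minimum.

By the mountain pass theorem on convex sets \cite[Ch.~II]{Str}, a $C^1$ function on a cube with two strict local minima has a stationary point that is not a local minimum. Hence $y$ is the only stationary point of $\Psi$, and it is the global minimum. This proves the inequality, which in turn implies uniqueness.
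\end{proof}

Since the minimizer is unique, the directional derivatives of $W$ in $a$ are those of $\Phi$ at $x(a)+a$.

\subsection{Contraction of edges}
The number $\kappa_e=1/d_e-x_e\geq0$ does not depend on $x_e$. We call an edge $e$ {\it free} if $\kappa_e\le\delta/2$ on the whole cube.

\begin{lem}\label{contr}
Let $e$ be an edge with an end $i$, and put $D=W(X/e,a/e)-W(X,a)$.

{\rm(i)} We always have $D\geq-\log(\deg i+m_i)$.

{\rm(ii)} If $e$ is free, then $D\geq0$.

{\rm(iii)} If $e$ is free and Lemma \ref{inner} applies to $(X,a)$, then $D\geq\frac1{16}(d_e-1)^2$, where $d_e$ is taken at $x(a)+a$.
\end{lem}

\begin{proof}
Extend a minimizer for $(X/e,a/e)$ to a point $x$ of the cube of $X$, and apply Lemma \ref{first}(ii). For (i) take $x_e=1$. For (ii) take $x_e=1-\kappa_e$, so that $d_e=1$ at $x$. For (iii) use the same point and Lemma \ref{inner}. The function $d_e$ is $2$-Lipschitz on the cube, because $\sum_fr_{ef}^2\le d_e/(1-\delta)\le2$, the sum being over edges.
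\end{proof}

Let $X$ be a subdivision of $Y$. We call the vertices of $Y$ {\it nodes}, and the subdivided edges {\it arcs}. An arc contains at most one vertex and at most one edge from each $\Gamma$-orbit. Fix an integer $R\geq4\Delta/\delta$.

We will use the following test for freeness. Let $e=ij$ and $\varphi=(1-\mathrm{dist}(j,\cdot)/R)_+$, with distances taken in $X-e$. Suppose that $\varphi_i=0$ and that the support of $\varphi$ contains at most one node. Then \eqref{basic} gives
\begin{equation}\label{tent}
\kappa_e\le\E(\varphi)-x_e\le\frac\delta4+\sum_{\varphi_l>0}m_l .
\end{equation}

\subsection{Almost optimal links}

\begin{lem}\label{trial}
Let $X_\Lambda$ be the subdivision in which all arcs have length $\Lambda$. For every $\mu>0$ there are $\Gamma$-invariant links $a$ on $X_\Lambda$ with all $m_i\le\mu$ and $W(X_\Lambda,a)\geq-o(\Lambda)$ as $\Lambda\to\infty$.
\end{lem}

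\begin{proof}
Fix $0<\eta<\mu/\Delta$ and an integer $l$. For $1\le j\le l$, join every two vertices at distance $5^j$ on the same arc by a link of conductance $\eta\,5^{-2j}$. Then $m_i\le\mu$.

Let $x$ be any point of the cube. Let $I$ be a segment of $5^j$ edges, $0\le j\le l$, at distance at least $\sqrt\Lambda$ from the nodes. Suppose that a function has increments $t_f$ on the edges of the arc containing $I$. By the Cauchy--Schwarz inequality, the links of length $5^i$ on this arc contribute at most $\eta\sum t_f^2$ to its energy. If $t$ is supported on $I$ and $i>j$, they contribute at most $2\eta\,5^{j-i}\sum t_f^2$. So increments supported on $I$ have energy at most $\sum\bigl(x_f+(j+\frac12)\eta\bigr)t_f^2$ on the arc.

Take $t_f=(x_f+(j+1)\eta)^{-1}$ on $I$. Let the function return linearly to zero along the next $\lfloor\sqrt\Lambda\rfloor$ edges, and let it vanish elsewhere. The return changes the energy by $o(1)$. Thus for large $\Lambda$ the resistance $d_I$ between the ends of $I$ satisfies
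$$
d_I\geq\sum_{f\in I}t_f\geq\sum_{f\in I}\bigl(y_j+y_j^2(1-x_f)\bigr),\qquad y_j=\frac1{1+(j+1)\eta}.
$$
Use the first of these inequalities for $j=0$ and the second for $j\geq1$. Lemma \ref{first}(i) gives
$$
2S\geq\sum_f\Bigl(\frac{x_f}{(x_f+\eta)^2}+\sum_{j=1}^l\eta\bigl(y_j^2+2y_j^3(1-x_f)\bigr)\Bigr)-O(\sqrt\Lambda),
$$
where $f$ runs over all edges. As $\eta\to0$ and $l\eta\to\infty$, the summand tends uniformly to $x_f^{-1}+2-x_f$. Comparison with a spanning tree gives $\log\det A\geq\sum_f\log x_f$. It remains to note that there are at least $n$ edges, and that
$$
\frac1{2x}+1-\frac x2+\log x\geq1\qquad\text{for }0<x\le1 . \qedhere
$$
\end{proof}

\subsection{The maximization problem}
Put $\nu=\delta/20$, and choose $\chi\geq2$ such that
\begin{equation}\label{chi}
\chi t/2>R|\Gamma|\bigl(1+\log(\Delta+2t)\bigr)\qquad\text{for all }t\geq3\nu .
\end{equation}
Then choose, in this order, $\mu>0$ sufficiently small, $\varepsilon>0$ sufficiently small, and $\Lambda$ sufficiently large.

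A {\it configuration} $(X,Z,a)$ consists of
\begin{itemize}
\item a $\Gamma$-invariant subdivision $X$ of $Y$ with all arc lengths in $[4R,\Lambda]$;
\item a $\Gamma$-orbit $Z$ of vertices, called marked;
\item $\Gamma$-invariant links $a$ with $m_i\le\mu$ for all $i\notin Z$.
\end{itemize}
Every edge has an unmarked end, so Lemma \ref{inner} applies. Put $m(Z)=\sum_{i\in Z}m_i$. Put $\chi_Z=\chi$ if $Z$ consists of nodes, and $\chi_Z=2\chi$ otherwise. We maximize
$$
J(X,Z,a)=W(X,a)+\varepsilon n-\chi_Z\bigl(m(Z)-\nu\bigr)_+ .
$$

{\it Step 1. The maximum is attained, and all arcs of a maximizer have length at least $\Lambda/2$.}

The marked vertices cut the arcs into a bounded number of segments. Contract the edges of each segment, starting from one end, until at most $R$ of them remain. These contractions are free by \eqref{tent}, since $R\mu\le\delta/4$. The resulting graph has a bounded number of edges. Contract it to a point, using Lemma \ref{contr}(i). This gives $W(X,a)\le C\log(n+m(Z))$, with $C$ independent of $\Lambda$.

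Hence $J\to-\infty$ as $m(Z)\to\infty$, and the maximum exists. Moreover, $J\le\varepsilon n+C'\log n$. By Lemma \ref{trial}, the maximum is at least $\varepsilon|X_\Lambda|-o(\Lambda)$. So a maximizer has $|X_\Lambda|-o(\Lambda)$ vertices, which proves the claim.
\smallskip

In Steps 2--4, $(X,Z,a)$ is any maximizer and $c=x(a)+a$.
\smallskip

{\it Step 2. If $Z$ is at distance between $1$ and $R$ from the nodes, then $m(Z)\le3\nu$.}

Suppose that $t=m(Z)>3\nu$. Contract the at most $R|\Gamma|$ edges between $Z$ and the nearest nodes, and mark these nodes. For the new marked orbit $Z'$ we have $m(Z')\le t+R|\Gamma|\mu\le t+\nu/2$. By Lemma \ref{contr}(i), $W+\varepsilon n$ decreases by at most $R|\Gamma|(\varepsilon+\log(\Delta+2t))$. The penalty decreases by at least $2\chi(t-\nu)-\chi(t-\nu/2)\geq\chi t/2$. By \eqref{chi}, this contradicts maximality.
\smallskip

Put $\omega=4\sqrt{|\Gamma|\varepsilon}$ if $m(Z)\le\nu/2$, and $\omega=4\sqrt{|\Gamma|(\varepsilon+2\chi\mu)}$ otherwise.
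\smallskip

{\it Step 3. Every edge $e$ with a marked end satisfies}
\begin{equation}\label{good}
1-\delta<x_e\le c_e<1,\qquad \partial\Phi/\partial c_e=0,\qquad d_e\geq1,\qquad b_e\le2\omega .
\end{equation}

Contract the edges of the orbit $\Gamma e$ one at a time, beginning with $e$. Each contraction is free by \eqref{tent}, applied at the end that was unmarked. Indeed, if $m(Z)\le3\nu$, the sum in \eqref{tent} is at most $3\nu+(\Delta R+|\Gamma|)\mu\le\delta/4$. Otherwise, by Step 2, the support of $\varphi$ consists of $R$ unmarked interior vertices of one arc.

Mark the image of $Z$. This raises $m(Z)$ by at most $|\Gamma|\mu$ and does not raise $\chi_Z$. So the penalty grows by at most $2\chi|\Gamma|\mu$, and it stays zero if $m(Z)\le\nu/2$. Maximality and Lemma \ref{contr}(ii),(iii) give $|d_e-1|\le\omega$.

Therefore $x_e=1/d_e-\kappa_e>1-\delta$, and stationarity gives $d_e-d_e^2+b_e\le0$. Thus $d_e\geq1$ and $b_e\le2\omega$. Since $e$ lies on a cycle, $c_e<1/d_e\le1$. So $x_e$ is an interior value, and the derivative vanishes.
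\smallskip

{\it Step 4. For $v\in Z$, the sum $m$ of the $a_{vj}$ over the vertices $j$ not adjacent to $v$ is less than $\mu/2$.}

Suppose that $m\geq\mu/2$, and take $v$ as the base vertex. Write the vector $(c_{vj})_j=A\mathbf 1$ as $\zeta+\xi$, where $\zeta$ is supported on the neighbours of $v$ and $\xi$ on the other vertices. Put $\Theta=\xi^TP\xi/m$. Since $P\xi+P\zeta=\mathbf 1$ and $P$ has nonnegative entries,
$$
0\le m(1-\Theta)=\xi^TP\zeta=\zeta^T\mathbf 1-\zeta^TP\zeta\le\sum_{e\ni v}c_e(1-c_ed_e)\le\Delta\sqrt{2\omega(\Delta+m)(\Delta+1)} .
$$
The sum is over edges, and the last inequality follows from Lemma \ref{first}(iii) and \eqref{good}. We also have $b(P\xi)=b(P\zeta)\le2\Delta^2\omega$.

If $m(Z)\le\nu/2$, then $\omega$ is as small as we wish compared with $\mu^2$. If $m(Z)>\nu/2$, then $m\geq\nu/(2|\Gamma|)-\Delta\mu\geq\nu/(4|\Gamma|)$, and $\omega$ is as small as we wish compared with $(\nu/|\Gamma|)^2$. In both cases $0.9\le\Theta\le1$ and $b(P\xi)\le0.1$.

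Consider the variation $\dot A=-\xi\xi^T$. In terms of links it is $\dot a_{vj}=-m\xi_j$ and $\dot a_{jl}=\xi_j\xi_l$. It keeps the links nonnegative, and $\dot m_v=-m^2$, $\dot m_j=-\xi_j^2$. By \eqref{var} and the Cauchy--Schwarz inequality,
$$
\dot W\geq\Theta^2-m\Theta-0.1 .
$$
If $m\le\frac12$, this is positive, and the penalty does not increase. If $m>\frac12$, then $\dot W>-m$, while the penalty decreases at a rate of at least $\chi m^2\geq m$. So the sum of the $\Gamma$-translates of this variation is admissible and increases $J$, a contradiction.
\smallskip

{\it Step 5. Conclusion.}

For each edge $e$ with a marked end, replace $a_e$ by $0$ and $x_e$ by $c_e$. By \eqref{good} the new point $x$ is stationary, so $W$ does not change by Lemma \ref{inner}. We obtain a maximizer in which all $m_i\le\mu$, by Step 4. It remains a maximizer when any other orbit is marked. Repeating the procedure for every orbit, we obtain a maximizer whose links vanish on all edges.

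Fix its graph $X$. Let $\mathcal A$ be the compact set of $\Gamma$-invariant links that vanish on the edges and have all $m_i\le\mu$. Let $\mathcal A_0\subset\mathcal A$ be the set where $W$ is maximal. Each $a\in\mathcal A_0$ maximizes $J$ for every choice of $Z$. Hence all $m_i<\mu/2$, and \eqref{good} holds for all edges.

By Lemma \ref{cone}, the components of the gradient $\dot c$ on non-adjacent pairs define a direction pointing into $\mathcal A$. The partial derivatives of $\Phi$ on the edges vanish, so the derivative of $W$ in this direction is the squared norm of $\dot c$. Thus $\dot c=0$. If some $c_{ij}$ vanished, we could find such a pair with a common neighbour in the graph of positive conductances, contrary to Lemma \ref{cone}. So $\mathcal A_0$ lies in the interior of $\mathcal A$, and the networks $x(a)+a$, $a\in\mathcal A_0$, are critical points satisfying \eqref{shape}.

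By Lemma \ref{convex}, $x(a)$ is a nondegenerate interior minimum for all $a$ in a small compact neighbourhood $\mathcal N$ of $\mathcal A_0$. Let $U$ be a small neighbourhood of $\{x(a)+a: a\in\mathcal N\}$. If $\widetilde\Phi$ is $C^2$-close to $\Phi$, the implicit function theorem gives a $C^1$ map $\tilde x$ on $\mathcal N$, close to $x$, with $\partial_x\widetilde\Phi(\tilde x(a)+a)=0$. The function $\widetilde\Phi(\tilde x(a)+a)$ is uniformly close to $W+n$, so it attains its maximum in the interior of $\mathcal N$. This gives a critical point of $\widetilde\Phi$. Proposition \ref{robust} and Theorem \ref{thm2} are proved.\qed

\section{Einstein metrics on the classical groups}

\subsection{The graph}
Take $k$ cycles of length four with one common vertex $o$. Replace each vertex $h$ by two vertices $h^+,h^-$, and each edge $hh'$ by the four edges $h^\pm h'^{\pm}$. Add a vertex $*$ adjacent to $o^+$ and $o^-$. The resulting graph $Y$ is $2$-connected. Let $\Gamma\cong\mathbb Z_2^{3k+1}$ be generated by the swaps $h^+\leftrightarrow h^-$, and let $\iota$ be the product of all these swaps.

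Fix $X$ and $U$ from Proposition \ref{robust} with $\delta=1/4$. The only vertex of $X$ fixed by $\iota$ is $*$. We call the elements of $V=(X\setminus\{*\})/\iota$ {\it sites}, and we choose a representative of each site.

Take $*$ as the base vertex. The matrix $A$ of a $\Gamma$-invariant network splits into even and odd parts,
$$
(A_0)_{vw}=A_{vw}+A_{v,\iota w},\qquad (A_1)_{vw}=A_{vw}-A_{v,\iota w}\qquad(v,w\in V).
$$
For positive definite matrices $A_i$ write $P_i=A_i^{-1}$ and $[ijl]=\sum_{v,w}(A_i)_{vw}(P_j)_{vw}(P_l)_{vw}$. Then
\begin{equation}\label{even}
\Phi=\sum_{i=0,1}(2\tr P_i+\log\det A_i)-\tfrac12[000]-\tfrac12\bigl([011]+2[101]\bigr).
\end{equation}
For a network in $U$, \eqref{shape} shows that $(A_1)_{vw}\neq0$ whenever the sites $v,w$ are adjacent.

\subsection{Powers of a simple group}\label{power}
Let $\K=\R$, $\mathbb C$ or $\mathbb H$. Let $F$ be $SO(2q)$, $SU(2q)$ or $Sp(2q)$ respectively, acting on $\K^{2q}$. Put
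$$
z=\frac12\begin{pmatrix}0&-I_q\\ I_q&0\end{pmatrix},\qquad \sigma=\Ad\exp(\pi z).
$$
Write $\mf f=\mf f_0\oplus\mf f_1\oplus\mf f_2$, where $\mf f_1$ is the $(-1)$-eigenspace of $\sigma$, $\mf f_2=\R z$, and $\mf f_0$ is the semisimple part of the centralizer of $z$. Put $D_i=\dim\mf f_i$. In the three cases, $(D_0,D_1)$ equals $(q^2-1,\,q^2-q)$, $(2q^2-2,\,2q^2)$ and $(4q^2-1,\,4q^2+2q)$.

Let $K$ be the centralizer of $z$ in the unitary group of $\K^{2q}$, extended by complex conjugation if $\K=\mathbb C$. Let $\widehat K$ be generated by $K$ and $\diag(I_q,-I_q)$. For large $q$, the $\widehat K$-modules $\mf f_i$ are absolutely irreducible and pairwise inequivalent. Both $\widehat K$ and $\Gamma$ act on the Lie algebra
$$
\mf l=\{f:X\setminus\{*\}\to\mf f\mid f\circ\iota=\sigma\circ f\}=\bigoplus_{v\in V}\mf l_v,\qquad\mf l_v\cong\mf f .
$$
The metrics invariant under both groups are $g_{\mf l}=\bigoplus_iA_i\otimes Q|_{\mf f_i}$. Here $(A_0,A_1)$ comes from a $\Gamma$-invariant network, and $A_2$ is a $\Gamma$-invariant positive definite matrix.

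The sums of the $C_{abc}^2$ over $\mf f_2\times\mf f_1\times\mf f_1$, $\mf f_0\times\mf f_1\times\mf f_1$ and $\mf f_0\times\mf f_0\times\mf f_0$ are $1$, $\frac12D_1-1$ and $D_0-\frac12D_1+1$. Up to order, all other such sums vanish. Hence
\begin{align*}
\F_{\mf l}={}&\sum_{i=0,1}D_i(2\tr P_i+\log\det A_i)-(D_0-\tfrac12D_1+1)[000]-(\tfrac12D_1-1)\bigl([011]+2[101]\bigr)\\
&+\Bigl\{\log\det A_2-\tr\bigl((P_1\circ P_1)A_2\bigr)-2\tr\bigl((A_1\circ P_1-I)A_2^{-1}\bigr)\Bigr\}.
\end{align*}
We have $P_1\circ P_1>0$ by Schur's theorem, and $A_1\circ P_1-I\geq0$ by Fiedler's inequality. So the expression in braces has negative definite Hessian in $A_2$, and it tends to $-\infty$ as $A_2$ leaves compact sets. Its unique critical point is $\Gamma$-invariant, depends smoothly on $A_1$, and does not depend on $q$.

Substitute this value of $A_2$ and divide by $D_1$. We get a function $\Phi_q$ of the network. By \eqref{even}, $\Phi_q\to\Phi$ in $C^2(\overline U)$ as $q\to\infty$. We fix $q$ so large that Proposition \ref{robust} applies to $\Phi_q$ and to all functions sufficiently $C^2$-close to it.

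\subsection{The embedding into a simple group}
Put $p=|V|+1>4$, and write $N=2qpr+s$ with $0\le s<2qp$. We fix $s$ and let $r\to\infty$. Decompose
$$
\K^N=E_0\oplus\bigoplus_{v\in V}E_v,\qquad E_0=\K^{2qr+s},\qquad E_v=\K^{2q}\otimes\R^r .
$$
Let $\mf g$ be $\mf{so}(N)$, $\mf{su}(N)$ or $\mf{sp}(N)$, according to $\K$. It is the sum of the simple diagonal blocks $\mf g_{vv}$, the off-diagonal blocks $\mf g_{vw}=\mf g_{wv}$, and the centre $\mf t$ of the block-diagonal subalgebra. Here $v,w\in V\cup\{0\}$, and $\mf t=0$ unless $\K=\mathbb C$. Embed $\mf l_v$ into $\mf g_{vv}$ by its action on $\K^{2q}$. Let $\mf m_{vw}$ be the part of $\mf g_{vw}$ orthogonal to $\mf l$, so that
$$
\mf g=\mf l\oplus\mf t\oplus\mf m,\qquad \mf m=\bigoplus\mf m_{vw}.
$$

Let $H_0\subset\Aut(\mf g)$ be generated by the groups $O(r)$ acting on the individual $E_v$, the unitary group of $E_0$, and $\exp\mf t$. The group $\widehat K$ acts on all $E_v$, $v\in V$, simultaneously. On $E_0$ its linear elements act trivially, and its antilinear elements act by conjugation. The action of an element of $\Gamma$ on $\mf l$ extends to $\mf g$: it permutes the $E_v$, with the factor $\exp(\pi z)$ wherever $\sigma$ occurs. Let $H$ be generated by $H_0$, $K$ and these extensions. Define $\widehat H$ in the same way with $\widehat K$.

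The fixed space of $H_0$ is $\mf l\oplus\mf t$, and different $\mf m_{vw}$ have no common $H_0$-constituents. Complex conjugation fixes $z$ and acts on $\mf t$ by $-1$, so $\mf l$ and $\mf t$ have no common $K$-constituents. Therefore
\begin{equation}\label{blocks}
\text{every $H$-invariant endomorphism of $\mf g$ preserves $\mf l$, $\mf t$ and each $\mf m_{vw}$.}
\end{equation}

Let $\mathcal M$ be the set of $H_0$-invariant metrics on $\mf m$. The $O(r)$-modules that occur are built from $\R^r$, $\Lambda^2\R^r$ and $S^2_0\R^r$, with fixed multiplicity spaces. So $\mathcal M$ does not depend on $r$ for large $r$, and the coefficients of $\tr$ and $T$ are rational functions of $r$.

Let $g=g_{\mf l}\oplus g_{\mf t}\oplus M$ with $M\in\mathcal M$. Let $\{e_a\}$ and $\{f_b\}$ be $g$-orthonormal bases of $\mf l$ and $\mf m$. Collecting terms in \eqref{F}, we get, up to a constant,
\begin{align*}
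\F_{\mf g}={}&\F_{\mf l}(g_{\mf l})+\mathcal B(M)-\sum_a\bigl\|\ad e_a|_{\mf m}+(\ad e_a|_{\mf m})^*\bigr\|^2-\sum_{b,c}\bigl|[f_b,f_c]_{\mf l}\bigr|^2\\
&+\Bigl\{\log\det g_{\mf t}-\sum_{b,c}\bigl|[f_b,f_c]_{\mf t}\bigr|^2\Bigr\}.
\end{align*}
Norms and adjoints refer to $g$. The function $\mathcal B$ consists of the terms with all indices in $\mf m$, and it is $\Ad(F^V)$-invariant.

Let $M$ vary in a compact subset of $\mathcal M$, and let $g_{\mf l}$ vary in a fixed compact set of metrics on the abstract algebra $\mf l$. The restriction to $\mf l$ of the form $Q$ of $\mf g$ grows like $r^2$. Hence the eigenvalues of $g$ on $\mf l$ are $O(r^{-2})$, and so is the last sum in the first line. The expression in braces has a unique critical point $g_{\mf t}$, which is uniformly comparable to $Q|_{\mf t}$. Substituting it adds a bounded $\Ad(F^V)$-invariant function to $\mathcal B$. With $D=\dim\mf g_{vv}\asymp r^2$ we obtain
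\begin{equation}\label{split}
\F_{\mf g}=\F_{\mf l}(g_{\mf l})+D\bigl(\beta_r(M)-\gamma_r(g_{\mf l},M)\bigr)+O(r^{-2}),
\end{equation}
where $D\gamma_r$ is the sum over $a$. By rationality of the coefficients, the estimate holds with all derivatives, and $\beta_r,\gamma_r$ converge with all derivatives to functions $\beta,\gamma$.

The functions $\gamma_r$ and $\gamma$ vanish, together with their first derivatives, at every $\Ad(F^V)$-invariant $M$. At such a point the Hessian of $\gamma$ in $M$ is positive semidefinite, and its kernel consists of the $\Ad(F^V)$-invariant directions.

\subsection{The limiting metric}
Put $y=1/(p+1)$ and $\lambda=p+2-2y$. Put $x_{vv}=y$, and $x_{vw}=1$ for $v\neq w$. Let $M_\infty$ be equal to $\lambda x_{vw}Q/p$ on $\mf m_{vw}$. We call a variation of $M_\infty$ {\it scalar} if it is scalar on every $\mf m_{vw}$, and {\it traceless} if it is traceless on every $\mf m_{vw}$.

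\begin{lem}\label{base}
The metric $M_\infty$ is a critical point of $\beta$. For every $g_{\mf l}$, the Hessian of $\beta-\gamma(g_{\mf l},\cdot)$ at $M_\infty$ is the orthogonal sum of a nondegenerate form on the scalar variations and a negative definite form on the traceless ones.
\end{lem}

\begin{proof}
Since $\dim(\mf l\oplus\mf t)$ is bounded, $\beta(M)$ is, up to a constant, the limit of $\F_{\mf g}/D$ at the extension of $M$ to $\mf g$ by a fixed multiple of $Q$. We compute in this limit, and we divide all traces by $D$.

Use an adapted $Q/p$-orthonormal basis. For a basis vector $b$ in $\mf g_{vw}$ and any index $u$, the pairs with one vector in $\mf g_{uv}$ and the other in $\mf g_{uw}$ contribute $1$ to $\sum_{a,c}C_{abc}^2$. So the metric with weights $x_{vw}$ has
$$
4\Ric=\Bigl(2p+\sum_u\frac{x_{vw}^2-x_{uv}^2-x_{uw}^2}{x_{uv}x_{uw}}\Bigr)\frac Qp\qquad\text{on }\mf g_{vw}.
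$$
The factor in parentheses is $\lambda$ for $v\neq w$, and $1+(p-1)y^2=\lambda y$ for $v=w$. Thus $M_\infty$ is critical.

Consider a curve $M_\infty e^{th}$, and choose the basis so that $h$ is diagonal, with eigenvalues $h_a$. Up to a positive factor, the second derivative of $\beta$ is the limit of
$$
\frac1D\sum_{a,b,c}C_{abc}^2\Bigl(\frac{2h_a^2}{x_a}-\frac{x_c}{x_ax_b}(h_c-h_a-h_b)^2\Bigr).
$$
Scalar and traceless variations are orthogonal for this form, by invariance under the block-diagonal subgroup. Write it as $\mathrm{I}+\mathrm{II}+\mathrm{III}$, according to whether three, one or none of the indices lie in diagonal blocks. Omitting the factor $1/D$, we have
\begin{align*}
\mathrm{I}&=\frac1y\sum_v\bigl(|h_{vv}|^2-\langle\Cas h_{vv},h_{vv}\rangle\bigr),\\
\mathrm{II}&=\sum_{a\ \mathrm{diag.};\ b,c\ \mathrm{off}}C_{abc}^2\Bigl(2h_b^2+2h_c^2-\frac2y(h_b-h_c)^2-y(h_a-h_b-h_c)^2\Bigr),\\
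\mathrm{III}&=\sum_{a,b,c\ \mathrm{off}}C_{abc}^2\,(2h_ah_b-h_a^2).
\end{align*}
Here $\Cas$ is the Casimir operator of $\bigoplus\mf g_{vv}$, and $h_{vv}$ is the part of $h$ on $\mf g_{vv}$.
\smallskip

Let $h$ be traceless, with off-diagonal part $h'$. On all nontrivial constituents of $\mathrm{End}(\mf g_{vw})$, $v\neq w$, the limiting Casimir eigenvalue is at least $1$. Therefore $\mathrm{II}\le(4-2/y)|h'|^2$. Also $\mathrm{III}\le(p-2)|h'|^2$, so $\mathrm{II}+\mathrm{III}\le-p|h'|^2$.

The module $S^2_0\mf g_{vv}$ has three irreducible constituents. One is isomorphic to the traceless Hermitian operators on $E_v$, and its limiting Casimir eigenvalue is $1$. For the other two it is $2$. Thus $\mathrm{I}\le0$. If $h$ is $\Ad(F^V)$-invariant, it has no component in the first constituent, because $F\times O(r)$ acts irreducibly on $E_v$ and $h_{00}=0$. In that case $\mathrm{I}=-\frac1y\sum|h_{vv}|^2$.

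So the Hessian of $\beta$ is nonpositive on traceless variations, and negative on the nonzero invariant ones. Subtracting the Hessian of $\gamma$ makes it negative definite.
\smallskip

Let $h$ be scalar. Then $\gamma$ does not contribute. Denote the diagonal values by $t_v$ and the off-diagonal values by $h_{vw}$. Put $s_v=\sum_{w\neq v}h_{vw}$. Note that $|h'|^2=\sum_{v\neq w}h_{vw}^2$, summed over ordered pairs. The formulas above give
$$
\mathrm{I}+\mathrm{II}+\mathrm{III}=\bigl(p+1-(p-1)y\bigr)|t|^2+4y\langle t,s\rangle+2|s|^2-(p-4+4y)|h'|^2 .
$$
This form is negative definite on the subspace $\{t=0,\ s=0\}$. On its orthogonal complement $h_{vw}=\alpha_v+\alpha_w$ for some $\alpha$, and hence $|h'|^2\le\frac2{p-2}|s|^2$. There the form is at least $p|t|^2+4y\langle t,s\rangle+\frac{4-8y}{p-2}|s|^2$, which is positive definite.
\end{proof}

\begin{prop}\label{one}
For all sufficiently large $N$, there is an $\widehat H$-invariant metric $g$ on $\mf g$ with $\Ric=\frac14g$ such that the network of $g|_{\mf l}$ lies in $U$. The eigenvalues of $g$ on $\mf l$ are smaller than all its other eigenvalues.
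\end{prop}

\begin{proof}
We work with $\widehat H$-invariant metrics. The Hessian in Lemma \ref{base} stays nondegenerate on $\widehat H$-invariant variations, because its scalar part is invariant under permutations of the blocks and its traceless part is definite. The same holds for the variations that are also $\Ad(F^V)$-invariant.

By the implicit function theorem, $\beta_r$ has an $\Ad(F^V)$-invariant critical point $M_r\to M_\infty$. It is a critical point of $\beta_r-\gamma_r(g_{\mf l},\cdot)$ for every $g_{\mf l}$, and it is uniformly nondegenerate. Applying the implicit function theorem again, we find a critical point $M=M_r+O(r^{-4})$ of \eqref{split} in the variable $M$. After this substitution, \eqref{split} becomes
$$
\F_{\mf l}(g_{\mf l})+\mathrm{const}+O(r^{-2}),
$$
with all derivatives. Now eliminate $A_2$, in which the Hessian is nondegenerate by Subsection \ref{power}. Subtracting the constant and dividing by $D_1$, we get a function that tends to $\Phi_q$ in $C^2(\overline U)$. For large $r$ it has a critical point in $U$. This gives a critical point of $\F_{\mf g}$ among $\widehat H$-invariant metrics. Its eigenvalues are $O(r^{-2})$ on $\mf l$, and they are bounded away from zero on $\mf t\oplus\mf m$. There are finitely many values of $s$, so all large $N$ are covered.
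\end{proof}

\section{The proof of Theorem \ref{thm1}}

\subsection{A symmetry of the Einstein equation}
Fix one of the $k$ cycles, with vertices $o,h_1,h_2,h_3$. Let $V_1,\dots,V_4$ be the sets of sites over the interiors of its four edges, in this order. For $\theta\in\R$ and $1\le s\le4$, let $\rho_s\in\Aut(\mf g)$ be induced by $\exp(\theta z)$ on the spaces $E_v$ with
$$
v\in V_1\cup\{h_1\}\cup\dots\cup V_{s-1}\cup\{h_{s-1}\},
$$
and by the identity on the other summands of $\K^N$. In particular $\rho_1=\mathrm{Id}$. The group $H$ preserves each $V_s$ and commutes with each $\rho_s$.

Let $\mathcal C$ be the algebra of $H$-invariant endomorphisms of $\mf g$. By \eqref{blocks}, each element of $\mathcal C$ is a sum of {\it components} $\mf l_w\to\mf l_v$, $\mf m_{vw}\to\mf m_{vw}$ and $\mf t\to\mf t$. The {\it support} of a component is $\{v,w\}\cap V$ in the first two cases, and is empty in the third.

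\begin{lem}\label{cage}
If the support of a component of an element of $\mathcal C$ misses $V_s$ and $V_{s'}$, then conjugation by $\rho_s$ and conjugation by $\rho_{s'}$ have the same effect on this component.
\end{lem}

\begin{proof}
Let $s<s'$ and $\Sigma=\{h_s\}\cup V_{s+1}\cup\dots\cup V_{s'-1}\cup\{h_{s'-1}\}$. The automorphism $\rho=\rho_{s'}\rho_s^{-1}$ rotates exactly the sites in $V_s\cup\Sigma$. If the support misses $\Sigma$, then $\rho$ acts trivially on the component. If the support lies in $\Sigma$, then $\rho$ acts on the component as the element $\exp(\theta z)\in K$ does, that is, trivially.

Otherwise the support is $\{v,w\}$ with $v\in\Sigma$ and $w\notin\Sigma\cup V_s\cup V_{s'}$. The product of the swaps at $h_s,\dots,h_{s'-1}$ acts by $\exp(\pi z)$ on $E_v$, and trivially on $E_w$. So the component is invariant under the rotation of the single site $v$ by the angle $\pi$. The rotations of one site act on $\mf m_{vw}$ with weights $\pm\frac12$, and on $\mf l_v$ with weights $0,\pm1$. Hence they act on components with this support with weights $0,\pm1$. It follows that our component has weight $0$.
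\end{proof}

Define $\tau_\theta:\mathcal C\to\mathcal C$ by conjugating each component by any $\rho_s$ such that $V_s$ misses its support. This map is well defined by Lemma \ref{cage}, and its inverse is $\tau_{-\theta}$.

\begin{lem}\label{hidden}
The map $\tau_\theta$ is an algebra automorphism. It commutes with transposition and preserves $\tr$ and $T$. Consequently, it takes $H$-invariant metrics with $\Ric=\frac14g$ to metrics with the same properties and the same volume.
\end{lem}

\begin{proof}
The assertions about transposition and trace are immediate, and so is multiplicativity on $\mf t$ and on each $\mf m_{vw}$.

For $A,B\in\mathcal C$, consider the component $\sum_vA^{uv}B^{vw}$ of $AB$ from $\mf l_w$ to $\mf l_u$. Choose $s\neq s'$ such that $V_s$ and $V_{s'}$ both miss $\{u,w\}$. In $\tau_\theta(A)\tau_\theta(B)$, the terms with $v\notin V_s$ are conjugated by $\rho_s$, and the terms with $v\in V_s$ by $\rho_{s'}$. The sum of the latter terms is a component of $A\Pi B\in\mathcal C$, where $\Pi$ is the projection onto $\bigoplus_{v\in V_s}\mf l_v$. By Lemma \ref{cage}, we may replace $\rho_{s'}$ by $\rho_s$ for this sum. This proves multiplicativity.

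The value of $T$ on three components can be nonzero only if the union of their supports has at most three elements. Indeed, nonzero structure constants occur only for triples of vectors in $\mf g_{uv}\times\mf g_{vw}\times\mf g_{wu}$ or in $\mf t\times\mf g_{vw}\times\mf g_{vw}$, and only the components within $\mf l$ move vectors between blocks. So one of the four sets $V_s$ misses all three supports. Then $\tau_\theta$ conjugates the three components by the same automorphism $\rho_s$, which preserves $T$.

It follows that $\tau_\theta$ preserves spectra, positive definiteness and the function \eqref{F}. Hence it permutes the critical points of \eqref{F} on the set of $H$-invariant metrics.
\end{proof}

Let $g$ be the metric from Proposition \ref{one}, and let $\tau^j$ be the map associated with the $j$-th cycle. Then
$$
g_\theta=\tau^1_{\theta_1}\cdots\tau^k_{\theta_k}(g),\qquad\theta\in(0,\pi)^k,
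$$
is a real-analytic family of left-invariant metrics on $G$ with $\Ric(g_\theta)=\frac14g_\theta$ and with constant volume.

\subsection{Isometries between the metrics $g_\theta$}
We use the theorem of T.~Ochiai and T.~Takahashi \cite{OT}: for a left-invariant metric on a compact connected simple Lie group, the identity component of the isometry group is contained in the group generated by left and right translations. The metrics $g_\theta$ are not bi-invariant. So the left translations form the only connected normal subgroup of this identity component with Lie algebra isomorphic to $\mf g$. An isometry between $g_\theta$ and $g_{\theta'}$ that fixes the unit therefore normalizes the left translations, and it is an automorphism. By the last assertion of Proposition \ref{one}, its differential preserves $\mf l$.

Choose a closed path of adjacent sites $o=v_0,v_1,\dots,v_t=o$ that goes once around the $j$-th cycle, with $v_1\in V_1$. Let $g_\theta^{vw}$ be the component of $g_\theta$ from $\mf l_w$ to $\mf l_v$, and put
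$$
w_j(g_\theta)=\tr\bigl(g_\theta^{v_0v_1}g_\theta^{v_1v_2}\cdots g_\theta^{v_{t-1}v_t}\bigr).
$$
The function $w_j$ is invariant under inner automorphisms of $\mf l$.

The maps $\tau^i$ with $i\neq j$ do not change the factors of this product. To compute the effect of $\tau^j$, use $\rho_1$ for the factors whose support misses $V_1$, and $\rho_3$ for the others. By $K$-invariance only the first factor changes, and it is multiplied by $\Ad\exp(-\theta_jz)$. This operator is the identity on $\mf f_0\oplus\mf f_2$, and its trace on $\mf f_1$ is $D_1\cos\theta_j$. Hence
$$
w_j(g_\theta)=\alpha_j+\alpha_j'\cos\theta_j ,
$$
where $\alpha_j'$ is a nonzero multiple of $\prod_i(A_1)_{v_{i-1}v_i}$. This product is nonzero, since the network lies in $U$.

The inner automorphisms have finite index in $\Aut(\mf l)$. So each $w_j$ takes finitely many values on the members of the family isometric to a given $g_\theta$. It follows that every isometry class contains $g_\theta$ for only finitely many $\theta$.

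Finally, the orbits of the compact group $\Aut(\mf g)$ on inner products are separated by finitely many invariant polynomials. Their values at $g_\theta$ define a smooth map on $(0,\pi)^k$ with finite fibres. By the constant rank theorem this map has rank $k$ somewhere, so it is injective on an open ball. The metrics $g_\theta$ with $\theta$ in this ball are pairwise non-isometric. Theorem \ref{thm1} is proved.\qed

\begin{remark}
The finiteness conjecture stated in \cite{BWZ} concerns spaces whose isotropy summands are pairwise inequivalent. A Lie group does not satisfy this hypothesis, and Theorem \ref{thm1} does not decide that conjecture.
\end{remark}

The proof involves three successive large parameters $\Lambda$, $q$ and $r$, and it gives no useful bound for $N_0$.

\begin{ques}
What is the smallest compact simple Lie group with infinitely many non-homothetic left-invariant Einstein metrics? Does any exceptional group have this property?
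\end{ques}

\begin{ques}
Does $SU(2)^n$ carry a continuous family of non-homothetic left-invariant Einstein metrics for some $n$?
\end{ques}

\end{document}
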